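\documentclass[12pt]{amsart}
\usepackage{times,amssymb}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Po}{\mathbb P}
\newcommand{\mF}{\mathcal F}
\newcommand{\mN}{\mathcal N}
\newcommand{\mJ}{\mathcal J}
\newcommand{\Ol}{\mathcal O}
\newcommand{\de}{\partial}
\newcommand{\debar}{\overline{\partial}}
\newcommand{\va}{\varphi}
\newcommand{\BB}{\mathrm{BB}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Rationality of Baum-Bott residues]{Rationality of Baum-Bott residues in high degree and on projective spaces}
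\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Baum-Bott rationality conjecture for foliations of codimension $q$ in every degree greater than $3q$. We also show that a foliation of rank at least two on a projective space is, outside a connected set, locally a fibration with isolated singularities. Consequently its Baum-Bott residues have integer degree.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mF$ be a singular holomorphic foliation of rank $p$ and codimension $q$ on a complex manifold of dimension $n=p+q$. A polynomial $\va$ of degree $d>q$ in the Chern classes of the normal sheaf localizes on the singular set. Each compact connected component $Z$ of that set thus carries a residue
\[
\BB_\va(\mF;Z)\in H_{2n-2d}(Z,\C),
\]
introduced by Baum and Bott \cite{BB}. For $d=q+1$ the residues can move with the foliation. Bracci and Suwa \cite{BrS} showed that they move continuously, and used this to compute them. For $d>q+1$, Baum and Bott proved a rigidity theorem and conjectured that the residue is a rational class whenever $\va$ has rational coefficients.

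The cases of this conjecture found in the literature restrict the singularities or the polynomial. They include certain singularities of complete intersection type \cite{Su1}, smooth components with a maximally resonant semisimple transverse type \cite{CSe}, and suitable pull-backs \cite{CSu}. Others come from the Nash modification \cite{Se,BS}, among them the multiples of $c_k$ for $k>q$ (see also \cite{Ba}).

This paper contains two results which assume nothing about the singularities. The first holds on every complex manifold.

\begin{theorem}\label{intro-high}
Let $Z$ be a compact connected component of the singular set of a holomorphic foliation $\mF$ of codimension $q$. If $\va$ has rational coefficients and degree $d>3q$, then $\BB_\va(\mF;Z)\in H_{2n-2d}(Z,\Q)$.
\end{theorem}

Hence in each codimension the conjecture holds for all but finitely many Chern monomials. The more precise Theorem \ref{high} gives a topological formula for the residues, and covers $c_1^d$ as soon as $d\geq 2q+2$.

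The second result concerns all degrees $d>q$, on projective space. Call a point \emph{tame} if near it the leaves are given by a holomorphic map to $\C^q$ whose fiber through the point has at most an isolated singularity. The \emph{degree} of a residue is its image in $H_{2n-2d}(\Po^n,\C)=\C$.

\begin{theorem}\label{intro-proj}
Let $\mF$ be a holomorphic foliation of rank $p\geq 2$ and codimension $q\geq1$ on $\Po^n$.
\begin{enumerate}
\item The points which are not tame form a non-empty connected algebraic set $\Sigma$, of dimension at least $p-1$.
\item Let $\va$ have integer coefficients and degree $d>q$, and let $Z$ be any connected component of the singular set. Then $\BB_\va(\mF;Z)$ has integer degree. If $Z$ does not contain $\Sigma$, the residue itself is an integral class.
\end{enumerate}
\end{theorem}

In particular all residues of top degree $d=n$ are integers. This fails in rank one: the example in \cite{BrS} has a residue equal to $1/t$, where $t$ is a parameter.

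These theorems do not settle the conjecture in general. Theorem \ref{intro-high} leaves out finitely many monomials for each $q$. For $d<n$, Theorem \ref{intro-proj} controls only the degree of the residue at the component containing $\Sigma$.

For $q=1$, the set $\Sigma$ is the union of the positive dimensional components of the singular set. Its connectedness on $\Po^3$ is a question of Cerveau, which is the subject of \cite{CCJS}. That preprint states a connectedness theorem for all foliations of rank $p\geq 2$ with ample normal determinant and singular set of dimension at most $p-1$. We do not use it, and Section \ref{examples} shows that it needs further hypotheses.

Theorem \ref{intro-high} is proved in Section \ref{sec-high}. The point is that a product of two compactly supported classes depends only on their images in ordinary cohomology. The proof of Theorem \ref{intro-proj} has a local and a global part. In Section \ref{sec-frob} we show that a point is tame unless it lies on a subvariety of the singular set which is tangent to limits of leaves. For this we use the formal graph of the foliation, as in the algebraicity criteria of Bost \cite{Bo} and Bogomolov and McQuillan \cite{BM}, to reduce to Malgrange's theorem \cite{Ma}. In Section \ref{sec-proj} we encode the Bott connection in a subvariety of $\Po^n\times\Po^n$. Its intersection with the diagonal is connected by the theorem of Fulton and Hansen \cite{FH}, and a variant of Bott's vanishing argument shows that all the subvarieties just mentioned meet this intersection.

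\section{Baum-Bott residues}\label{sec-res}

We recall the construction of \cite{BB}; see also \cite{Su2}. A \emph{foliation} on a complex manifold $M$ is an involutive coherent subsheaf $\mF\subset\Ol(TM)$ whose \emph{normal sheaf} $\mN=\Ol(TM)/\mF$ is torsion free. The \emph{singular set} $S$ is the set where $\mN$ is not locally free. We write $N$ for the normal bundle on $M\setminus S$, and $\overline v$ for the class in $\mN$ of a vector field $v$. Polynomials $\va$ are homogeneous in $c_1,\dots,c_n$, where $c_i$ has degree $i$.

A connection $\nabla$ on $N$ is \emph{basic} if it is of type $(1,0)$ and $\nabla_u\overline v=\overline{[u,v]}$ for holomorphic vector fields $u,v$ with $u\in\mF$. Basic connections can be patched by partitions of unity. By Bott's vanishing theorem they satisfy $\va(\nabla)=0$ when $\deg\va>q$.

Let $Z$ be a compact connected component of $S$, and let $V$ be a small regular neighborhood of $Z$. On $V$ the sheaf $\mN$ has a resolution by real analytic vector bundles $E_r\to\dots\to E_0$. Choose a basic connection $\nabla$ on $V\setminus Z$. Choose connections $\nabla^i$ on the $E_i$ which, outside a compact set, are compatible with the resolution and with $\nabla$. Put
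\[
c(\nabla^\bullet)=\prod_i c(\nabla^i)^{(-1)^i},
\]
and define $\va(\nabla^\bullet)$ by substituting these Chern forms in $\va$. This closed form represents $\va(\mN)$, and it equals $\va(\nabla)$ outside a compact set. If $d=\deg\va>q$ it therefore has compact support. Its class in
\[
H^{2d}_c(V,\C)\simeq H_{2n-2d}(Z,\C)
\]
does not depend on the choices, and is the residue $\BB_\va(\mF;Z)$. When $M$ is compact, the images of the residues in $H_{2n-2d}(M,\C)$ add up to the Poincar\'e dual of $\va(\mN)$.

A class is \emph{integral} if it comes from a class with integer coefficients. The next lemma is a form of the comparison used in \cite{Su1,Se,BS}.

\begin{lemma}\label{compare}
Let $\pi:\widetilde V\to V$ be a smooth proper modification which is an isomorphism over $V\setminus Z$. Let $Q$ be a vector bundle on $\widetilde V$ extending $N$, and let $D$ be a connection on $Q$ which is basic outside a compact set. If $\va$ has integer coefficients, $\deg\va>q$ and $\va(D)=0$, then $\BB_\va(\mF;Z)$ is integral.
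\end{lemma}

\begin{proof}
We may take $\nabla=D$ outside a compact set. Define forms $\gamma_k$ of degree $2k$ by
\begin{equation}\label{gamma}
\pi^*c(\nabla^\bullet)=c(D)\,(1+\gamma_1+\gamma_2+\cdots).
\end{equation}
They have compact support. The sequence $\pi^*E_r\to\dots\to\pi^*E_0\to Q$ is defined and exact off $\pi^{-1}(Z)$, so it determines a class in $K$-theory with compact supports. The $\gamma_k$ represent the Chern classes of this class (see \cite{Su2,BS}), hence are integral in $H^*_c(\widetilde V,\C)$. By \eqref{gamma},
\[
\pi^*\va(\nabla^\bullet)=\va(D)+\sum_k\gamma_k\wedge P_k,
\]
where the $P_k$ are polynomials with integer coefficients in the $c_i(D)$ and the $\gamma_j$. So $\pi^*\BB_\va(\mF;Z)$ is integral, and we conclude because $\pi_*\pi^*$ is the identity.
\end{proof}

\begin{corollary}\label{ck}
If a Chern monomial $\va$ is divisible by some $c_k$ with $k>q$, then $\BB_\va(\mF;Z)$ is integral.
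\end{corollary}

\begin{proof}
Take for $\widetilde V$ a resolution of the closure of the section $x\mapsto T_x\mF$ in the Grassmann bundle of $TV$, and for $Q$ the tautological quotient. Since $Q$ has rank $q$, every connection $D$ on it has $c_k(D)=0$.
\end{proof}

\section{Residues of high degree}\label{sec-high}

We keep the notation of Section \ref{sec-res}, and denote by $\iota:H^*_c(V)\to H^*(V)$ the map which forgets supports.

\begin{theorem}\label{high}
Let $\psi$ and $\chi$ be polynomials with rational coefficients, both of degree greater than $q$. There are classes $a,b\in H^*_c(V,\Q)$ with $\iota(a)=\psi(\mN)$ and $\iota(b)=\chi(\mN)$. For any such classes,
\[
\BB_{\psi\chi}(\mF;Z)=a\smile b .
\]
In particular this residue is rational.
\end{theorem}

\begin{proof}
Write $\rho_\psi,\rho_\chi\in H^*_c(V,\C)$ for the residues of $\psi$ and $\chi$. Then $\iota(\rho_\psi)=\psi(\mN)$ is a rational class in the image of $\iota$. Since $\iota$ is the complexification of a $\Q$-linear map, $\psi(\mN)$ has a rational preimage $a$. The same argument gives $b$.

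Let $\alpha,\alpha',\beta$ be closed forms with compact support, and suppose that $\alpha-\alpha'=d\gamma$ on $V$. Then $(\alpha-\alpha')\wedge\beta=d(\gamma\wedge\beta)$, and $\gamma\wedge\beta$ has compact support. So a product in $H^*_c(V,\C)$ does not change when one factor is replaced by a class with the same image under $\iota$. As $(\psi\chi)(\nabla^\bullet)=\psi(\nabla^\bullet)\wedge\chi(\nabla^\bullet)$, we get
\[
\BB_{\psi\chi}(\mF;Z)=\rho_\psi\smile\rho_\chi=a\smile\rho_\chi=a\smile b. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro-high}]
It is enough to treat a monomial $\va=c_{i_1}\cdots c_{i_s}$. By Corollary \ref{ck} we may assume that all $i_j\leq q$. Let $\psi=c_{i_1}\cdots c_{i_t}$ be the shortest initial product of degree greater than $q$. Its degree is at most $2q$, so $\chi=\va/\psi$ has degree at least $d-2q>q$. Theorem \ref{high} applies.
\end{proof}

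\begin{remark}
For $q=1$ the only monomial of degree greater than $q+1$ not covered by Corollary \ref{ck} and Theorem \ref{high} is $c_1^3$. For $q=2$ the exceptions are $c_2^3$ and the monomials of degree $4$ or $5$ in $c_1,c_2$.
\end{remark}

\section{A Frobenius theorem for algebraic foliations}\label{sec-frob}

In this section $X$ is a Zariski open subset of $\Po^n$, and $\mF$ is an algebraic foliation on $X$ of rank $p\geq2$. We put $U=X\setminus S$.

\begin{definition}
A point $x\in X$ is \emph{tame} if there is a holomorphic germ $f=(f_1,\dots,f_q):(X,x)\to(\C^q,0)$ such that the $df_i$ annihilate $\mF$ and are linearly independent at every point of $f^{-1}(0)\setminus\{x\}$.
\end{definition}

Regular points are tame.

\begin{lemma}\label{tame}
Near a tame point, $df_1,\dots,df_q$ is a basis of $\mN^*$, the set $S$ is the critical set of $f$, and $f|_S$ is finite. Moreover $S$ is empty or of pure dimension $q-1$ there.
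\end{lemma}

\begin{proof}
The critical set meets $f^{-1}(0)$ at most in $x$. So $f$ is finite on it, and by Sard's theorem it has dimension at most $q-1$. It is defined by the maximal minors of a $q\times n$ matrix, so it has no component of smaller dimension. The map $\Ol^q\to\mN^*$ given by the $df_i$ is an isomorphism off this set, which has codimension at least two. Both sheaves are reflexive, so it is an isomorphism. Finally, $S$ is the set where $\mN^*$ is not a subbundle of $T^*X$.
\end{proof}

Let $C\subset TX$ be the closure of the tangent bundle of $\mF|_U$. It is an irreducible variety of dimension $n+p$. Its fiber $C_x$ is the union of the limits at $x$ of tangent spaces to leaves.

\begin{definition}
An irreducible closed algebraic subvariety $Y\subset S$ is \emph{tangential} if $C_x\cap T_xY\neq\{0\}$ at every smooth point $x$ of $Y$.
\end{definition}

The condition on $x$ is Zariski closed in the smooth locus of $Y$. It is therefore enough to check it on a Zariski dense subset, or at the generic point.

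\begin{theorem}\label{frobenius}
A point of $X$ is tame if and only if it lies on no tangential subvariety.
\end{theorem}

One direction is easy. If $Y\subset S$ passes through a tame point, then $f|_Y$ is finite, hence an immersion at some smooth point $x$ of $Y$. Since $C_x\subset\ker df_x$, the variety $Y$ is not tangential.

For the converse, \emph{we fix for the rest of the section a point $o\in S$ which lies on no tangential subvariety}. We freely replace $X$ by a Zariski neighborhood of $o$.

\begin{lemma}\label{dim}
After shrinking $X$, we have $\dim C|_S\leq n$ and $\dim S\leq q-1$.
\end{lemma}

\begin{proof}
An irreducible component $B$ of $C|_S$ is a cone, so its image $Y\subset S$ is closed. We may assume that all these images contain $o$. If $\dim B>n$, then $\dim B_x+\dim Y>n$ for all $x\in Y$. The cone $B_x$ then meets $T_xY$ outside the origin, and $Y$ is tangential. This proves the first inequality.

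Consider the closure of the section $x\mapsto T_x\mF$ in the Grassmann bundle. If its fiber over $x$ is finite, the section extends over $x$ by Zariski's main theorem, and $x\notin S$. So for $x\in S$ the cone $C_x$ contains infinitely many $p$-planes, and $\dim C_x\geq p+1$. The second inequality follows from the first.
\end{proof}

We may assume that $X=\operatorname{Spec}R$ is an affine open subset of $\C^n$, with coordinates $z_1,\dots,z_n$ generating the ideal $\fm$ of $o$. Use coordinates $(z,z+y)$ on $X\times X$, and let $\pi_1,\pi_2$ be the projections. The ring of formal functions along the diagonal is $R[[y]]$. For $h\in R$ we write
\[
h'=h(z+y)\in R[[y]].
\]

The \emph{formal graph} $G$ of $\mF|_U$ is the smooth formal subscheme of the completion of $U\times U$ along the diagonal whose fiber over a point of $U$ is the formal leaf through that point; see \cite{Bo,BM}. On a Zariski open set $U_1$ where $\mF$ has a frame of commuting algebraic vector fields $v_1,\dots,v_p$, its ring of functions is $\Ol(U_1)[[s_1,\dots,s_p]]$, and $h'=\sum_\alpha v^\alpha(h)s^\alpha/\alpha!$. In an analytic chart where the leaves are the fibers of a submersion $f$, it is defined by $f(z)=f(z+y)$. We use two properties which follow from these descriptions.

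\begin{itemize}
\item[(G1)] The sheaf $\Ol_G$ on $U$ is complete for the ideal $\mJ=(y_1,\dots,y_n)$. We have $\mJ^k/\mJ^{k+1}=\operatorname{Sym}^k\mF^*$, and the class of $y_j$ is $dz_j|_{\mF}$.
\item[(G2)] There is an isomorphism $\tau:\pi_1^*N\to\pi_2^*N$ on $G$ such that a pair $(u_1,u_2)$, with $u_i$ a section of $\pi_i^*TX$, is tangent to $G$ if and only if $\tau(\overline u_1)=\overline u_2$. Indeed both bundles map isomorphically to the normal bundle of $G$.
\end{itemize}

Let $A=H^0(U,\Ol_G)$, and let $A_0\subset A$ be the image of $R[[y]]$. These rings embed in $\Ol(U_1)[[s]]$, so they are domains. They contain $R$ through $\pi_1$, and restriction to the diagonal is a retraction $A_0\to R$.

\begin{lemma}\label{finite}
The ring $A$ is a finite $A_0$-module. In particular it is Noetherian.
\end{lemma}

\begin{proof}
Filter $A$ by the ideals $H^0(U,\mJ^k)$, whose intersection is zero. By (G1), the graded ring embeds in
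\[
\bigoplus_k H^0(U,\operatorname{Sym}^k\mF^*)=\Ol(C|_U).
\]
By Lemma \ref{dim} and the hypothesis $p\geq 2$, the complement of $C|_U$ in the normalization of $C$ has codimension at least two. So $\Ol(C|_U)$ is the coordinate ring of this normalization, and is finite over $\Ol(TX)=R[y]$. Hence $\operatorname{gr}A$ is a finite $R[y]$-module. By successive approximation, lifts of homogeneous generators generate $A$ over $R[[y]]$.
\end{proof}

The next lemma says that the fiber of $\operatorname{Spec}A$ over $o$, which is a limit of leaves, is not contained in the singular set.

\begin{lemma}\label{prime}
There are a prime ideal $\fq\subset A$ containing $\fm$, and a function $g\in R$ vanishing on $S$, such that $g'\notin\fq$.
\end{lemma}

\begin{proof}
The ideal $\fm A_0$ is non-zero and proper. So in some chart of its blow-up, say
\[
A_1=A_0[z_2/z_1,\dots,z_n/z_1],
\]
the element $z_1$ is not a unit. The ring $R[[y]]$ is excellent \cite{Va}, so the normalization of $A_1$ is finite over $A_1$. Localize it at a minimal prime of $z_1$. We obtain a discrete valuation ring $O$, with uniformizer $\varpi$ and residue field $\kappa$, such that $\fm\subset\varpi O$.

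Choose a non-zero section $v=\sum a_j\,\de/\de z_j$ of $\mF$ on $X$. By (G2) the field $(0,v)$ is tangent to $G$. Thus $\sum a_j'\,\de/\de y_j$ induces a non-zero $R$-linear derivation $D_0$ of $A_0$, which we extend to the fraction field. Since $O$ is a localization of a finitely generated $A_0$-algebra, the valuation is bounded below on $D_0(O)$. So for a suitable integer $e$ the derivation $D=\varpi^eD_0$ satisfies
\[
D(O)\subset O,\qquad D(O)\not\subset\varpi O.
\]
Write $z_1=u\varpi^k$ with $u$ a unit and $k\geq1$. From $Dz_1=0$ we get $kD\varpi=-\varpi\,Du/u$. Hence $D$ preserves $\varpi O$ and induces a non-zero derivation $\overline D$ of $\kappa$.

The field $\kappa$ is algebraic over the subfield generated by the images of $A_0$ and of the $z_i/z_1$. The derivation $D$ kills the $z_i/z_1$, and $Da=\sum_j(\de a/\de y_j)Dy_j$ for $a\in R[[y]]$. As the characteristic is zero, it follows that
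\[
w=(\overline Dy_1,\dots,\overline Dy_n)\in\kappa^n
\]
is not zero.

The homomorphism $h\mapsto h'$ and the elements $Dy_j=\varpi^ea_j'$ define an $O$-valued point of $TX$. It lies in $C$, because $C$ is a closed cone containing the section $v$. Its reduction is a $\kappa$-valued point $(\zeta,w)$ of $C$. Here $\zeta$ lies over the generic point of the variety $Y$ defined by the prime ideal
\[
\fp=\{h\in R: h'\in\varpi O\}.
\]
For $h\in\fp$ we have $dh_\zeta(w)=\overline D(h')=0$, so $w$ is tangent to $Y$. Moreover $o\in Y$. Indeed, if $h(o)\neq0$, then $h'$ is a unit in $A_0/\fm A_0$, which is a quotient of $\C[[y]]$, and so $h\notin\fp$.

If $Y$ were contained in $S$, it would be a tangential subvariety through $o$. Therefore some $g\in R$ vanishes on $S$ and is not in $\fp$. By Lemma \ref{finite} there is a prime $\fq$ of $A$ lying over $A_0\cap\varpi O$, and it has the required properties.
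\end{proof}

\begin{lemma}\label{free}
The sheaf $\mN^*$ is free at $o$.
\end{lemma}

\begin{proof}
Take $\fq$ and $g$ as in Lemma \ref{prime}, and put $B=A_\fq$. The surjection $\Ol(TX)\to\mN$ splits over $\{g\neq0\}$. After replacing $g$ by a power, we get a homomorphism $\sigma:\mN\to\Ol(TX)$ with $\overline{\sigma(s)}=gs$. By (G2), the pairs
\[
\xi_i=\Big(g'\frac{\de}{\de z_i},\ (\pi_2^*\sigma)\circ\tau\Big(\overline{\frac{\de}{\de z_i}}\Big)\Big),\qquad i=1,\dots,n,
\]
are vector fields on $G$. They act on $A$ as derivations. Thus $\eta_i=\xi_i/g'$ are derivations of $B$ with $\eta_i(z_j)=\delta_{ij}$.

We claim that $z_1,\dots,z_n$ is a regular sequence in $B$; the argument is the usual one for Zariski's lemma on derivations. Suppose that $z_1a=0$. If $a=z_1^kb$, applying $\eta_1$ to $z_1^{k+1}b=0$ gives $(k+1)a=-z_1^{k+1}\eta_1b$. By induction $a\in z_1^kB$ for all $k$, and $a=0$ by Krull's intersection theorem. The derivations $\eta_2,\dots,\eta_n$ descend to $B/z_1B$, so the argument can be repeated. This proves the claim. By the local criterion of flatness \cite[Theorem 22.3]{Mat}, $B$ is faithfully flat over $R_\fm$.

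Dualizing a presentation $R^b\to R^n\to\mN\to0$, we write $\mN^*$ as the kernel of a matrix $\Phi:R^n\to R^b$, which has constant rank on $U$. On $G$, the bundles $\pi_1^*N^*$ and $\pi_2^*N^*$ are then the kernels of $\Phi$ and $\Phi'$. Take global sections, apply $\tau$ and localize at $\fq$. This gives
\[
\ker(\Phi:B^n\to B^b)\simeq\ker(\Phi':B^n\to B^b).
\]
The left side is $\mN^*\otimes_RB$, by flatness. The right side is free, because $\Phi$ has constant rank on $\{g\neq0\}$ and $g'$ is a unit in $B$. By faithful flatness, $\mN^*$ is free at $o$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{frobenius}]
Let $\omega_1,\dots,\omega_q$ be a basis of $\mN^*$ near $o$. It is an integrable Pfaff system, and the zero set $S$ of $\omega_1\wedge\dots\wedge\omega_q$ has codimension at least $p+1\geq3$ by Lemma \ref{dim}. Malgrange's theorem \cite{Ma} states that such a system is generated by the differentials of holomorphic germs $f_1,\dots,f_q$. We may assume that $f(o)=0$. It remains to see that $o$ is isolated in $S\cap f^{-1}(0)$.

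We first show that $C_x=\ker df_x$ for $x$ near $o$. Let $\widehat C\subset TX$ be defined by the $q$ equations $\omega_i(v)=0$. It agrees with $C$ over $U$. Grothendieck's connectedness theorem \cite[XIII, 2.1]{Gr} says that a subscheme defined by $q$ equations in the spectrum of a complete local domain of dimension $2n$ cannot be disconnected by removing a closed subset of dimension less than $2n-q-1=n+p-1$. The components of $\widehat C$ other than $C$ are cones lying over $S$. They meet $C$ inside $C|_S$, which has dimension at most $n<n+p-1$. So none of them passes through the zero vector at $o$, and $\widehat C=C$ over a neighborhood of $o$.

Suppose now that $S\cap f^{-1}(0)$ contains an irreducible germ of curve $\Gamma$ at $o$, and let $Y\subset S$ be its Zariski closure. At a general point $x$ of $\Gamma$ we have
\[
\{0\}\neq T_x\Gamma\subset\ker df_x\cap T_xY=C_x\cap T_xY.
\]
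These points are Zariski dense in $Y$, so $Y$ is tangential. This contradicts the choice of $o$.
\end{proof}

\section{Residues of foliations on projective spaces}\label{sec-proj}

Let $\mF$ be a foliation of rank $p\geq2$ on $\Po^n$. It is algebraic, so Section \ref{sec-frob} applies. It is defined by a homogeneous polynomial $q$-form $\omega$ on $\C^{n+1}$, whose zero set is the cone over $S$. Let $m>0$ be the weight of $\omega$ under scalar multiplication. By Lemma \ref{tame}, on the cone over a neighborhood of a tame point we have
\begin{equation}\label{local}
\omega=u\,df_1\wedge\dots\wedge df_q ,
\end{equation}
where $u$ has no zeros and is homogeneous of degree $m$.

For $[x]\in U$, the kernel $F_x$ of $\omega_x$ has dimension $p+1$ and contains $x$. Put
\[
L_x=\{w\in\C^{n+1}: i_w\omega_x=0,\ i_w(d\omega)_x=0\}.
\]
This space depends only on $[x]$. By \eqref{local} it equals $F_x\cap\ker du_x$. Since $du_x(x)=mu(x)\neq0$, we have
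\begin{equation}\label{split}
F_x=L_x\oplus\C x.
\end{equation}
The spaces $L_x$ are the horizontal spaces of the Bott connection on $\det N$. Let $W\subset\Po^n\times\Po^n$ be the closure of
\[
\{([x],[w]): [x]\in U,\ w\in L_x\setminus\{0\}\},
\]
and let
\[
K=\{x\in\Po^n:(x,x)\in W\}.
\]

\begin{lemma}\label{K}
The set $K$ is non-empty and connected, has dimension at least $p-1$, and contains no tame point.
\end{lemma}

\begin{proof}
The variety $W$ is irreducible of dimension $n+p-1>n$. By the Fulton-Hansen theorem \cite{FH}, such a variety has non-empty connected intersection with the diagonal. The diagonal has codimension $n$, which gives the bound on the dimension. Over a neighborhood of a tame point, \eqref{local} shows that $W$ lies in the closed set $\{du_x(w)=0\}$, and this set misses the diagonal.
\end{proof}

\begin{lemma}\label{meet}
Every tangential subvariety meets $K$.
\end{lemma}

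\begin{proof}
Suppose that $Y$ is tangential and disjoint from $K$. Let $e=\dim Y\geq1$. By \eqref{split}, a non-zero vector tangent to $\mF$ at $x\in U$ is tangent to a line joining $x$ to a point $w$ with $(x,w)\in W$. Passing to the limit, the same holds for every non-zero vector of $C_x$ with $x\notin K$, since the limit point $w$ is then different from $x$.

So for each smooth point $x$ of $Y$ there is a pair $(x,w)\in W$ such that the line through $x$ and $w$ is tangent to $Y$ at $x$. Choose an irreducible variety of such pairs which is dominant and generically finite over $Y$. Let $T$ be a resolution of its closure in $W$. It is a compact manifold of dimension $e$. Locally on $T$, lift the two maps to $\Po^n$ to holomorphic maps $x,w$ with values in $\C^{n+1}\setminus\{0\}$. Since $Y\cap K=\emptyset$, the vectors $x$ and $w$ are everywhere linearly independent.

Let $\ell=(\ell_0,\dots,\ell_n)$ be the linear form on $\C^{n+1}$ such that $\ell(x)=1$, $\ell(w)=0$, and $\ell$ vanishes on the orthogonal complement of $x$ and $w$. It depends smoothly on the point of $T$. Put $\gamma=\sum\ell_i\,dx_i$. If $x$ is multiplied by a holomorphic unit $h$, both $\gamma$ and $\de\log|x|^2$ change by $dh/h$, while $\gamma$ is unaffected by rescaling $w$. Their difference is therefore a global smooth $(1,0)$-form. So
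\[
\Theta=\debar\gamma=\sum_i\debar\ell_i\wedge dx_i
\]
is a global form, and by Stokes' theorem
\[
\int_T\Theta^e=\int_T(\debar\de\log|x|^2)^e\neq0,
\]
the last integral being a non-zero multiple of the degree of $Y$.

On the other hand, applying $\debar$ to $\ell(x)=1$ and $\ell(w)=0$ gives
\[
\sum_i x_i\,\debar\ell_i=\sum_i w_i\,\debar\ell_i=0.
\]
At a general point, $T\to Y$ is a local isomorphism and the line through $x$ and $w$ is tangent to $Y$. So there is a non-zero $(1,0)$-vector $v$ such that $dx(v)$ is a linear combination of $x$ and $w$. Then $i_v\Theta=0$, and the form $\Theta^e$, being of top degree, vanishes at that point. By continuity $\Theta^e=0$, a contradiction.
\end{proof}

We can now prove Theorem \ref{intro-proj}, in a slightly more precise form.

\begin{theorem}\label{main}
Let $\mF$ be a foliation of rank $p\geq2$ and codimension $q\geq1$ on $\Po^n$. The set $\Sigma$ of points which are not tame is a non-empty connected algebraic set of dimension at least $p-1$. Let $Z_0$ be the connected component of $S$ containing it, and let $\va$ have integer coefficients and degree $d>q$.
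\begin{enumerate}
\item Every connected component $Z\neq Z_0$ of $S$ has pure dimension $q-1$, and $\BB_\va(\mF;Z)$ is integral. It vanishes if $\va$ involves only $c_1,\dots,c_p$.
\item The degree of $\BB_\va(\mF;Z_0)$ is an integer. It equals the degree of $\va(\mN)$ if $\va$ involves only $c_1,\dots,c_p$.
\end{enumerate}
\end{theorem}

\begin{proof}
By Theorem \ref{frobenius}, $\Sigma$ is the union of the tangential subvarieties. It contains the connected set $K$ by Lemma \ref{K}, and each tangential subvariety meets $K$ by Lemma \ref{meet}. So $\Sigma$ is non-empty and connected.

By Noetherian induction, $S$ is a finite union of smooth irreducible locally closed strata $Y_i$, on each of which the condition $C_x\cap T_xY_i\neq\{0\}$ holds everywhere or nowhere. The closures of the strata of the first kind are tangential. Every tangential subvariety has a dense open subset in a single stratum, which must be of the first kind. Hence $\Sigma$ is algebraic, and $\dim\Sigma\geq\dim K\geq p-1$.

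Let $Z\neq Z_0$. All points of a neighborhood $V$ of $Z$ are tame. By Lemma \ref{tame}, $Z$ has pure dimension $q-1$, and $\mN^*$ is locally free on $V$ with local frames $df_1,\dots,df_q$. Let $Q$ be the dual bundle. Each such frame defines a local connection on $Q$ for which it is parallel, and this connection is basic off $Z$. Patching gives a connection $D$ on $Q$ over $V$ which is basic off $Z$. Then $\va(D)=0$ on $V\setminus Z$, hence on $V$. By Lemma \ref{compare}, with $\pi$ the identity, $\BB_\va(\mF;Z)$ is integral.

For $k\leq p$, the form $\gamma_k$ in \eqref{gamma} has its class in $H_{2n-2k}(Z,\C)$, which is zero because $n-k>q-1$. If $\va$ involves only $c_1,\dots,c_p$, no other $\gamma_k$ occurs in the proof of Lemma \ref{compare}, and the residue vanishes. This proves (1).

The degrees of all the residues add up to the degree of $\va(\mN)$, which is an integer. So (2) follows from (1).
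\end{proof}

\begin{remark}
For $q=1$, Lemma \ref{tame} and Theorem \ref{frobenius} show that the tame singular points are exactly the isolated ones. Theorem \ref{main} then says that the positive dimensional components of the singular set of a codimension one foliation on $\Po^n$, $n\geq3$, have connected union.
\end{remark}

\section{Two examples}\label{examples}

The first example shows that the tame components in Theorem \ref{main} do occur, and can be as large as $\Sigma$.

\begin{example}\label{net}
Let $F_0,\dots,F_q$ be forms of degree $e\geq2$ which define a smooth complete intersection $B\subset\Po^n$ of dimension $p-1\geq1$. Let $\mF$ be the foliation by the fibers of $F=[F_0:\dots:F_q]$. Its singular set is $B\cup T$, where $T$ is the set on which $dF_0,\dots,dF_q$ are linearly dependent, and $\det\mN=\Ol((q+1)e)$.

The set $T$ is non-empty, being the degeneracy locus of a $(q+1)\times(n+1)$ matrix of forms of positive degree. It is disjoint from $B$ because $B$ is a smooth complete intersection. So $F$ is a morphism on $T$, and it is finite there because it pulls $\Ol(1)$ back to an ample bundle. Hence all points of $T$ are tame, $T$ has pure dimension $q-1$, and $\Sigma=B$. For $q<d\leq n$, Theorem \ref{main} gives
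\[
\deg\BB_{c_1^d}(\mF;B)=\big((q+1)e\big)^d,
\]
and the residues of $c_1^d$ along $T$ vanish.

For $n=4$ and $q=2$, both $B$ and $T$ are curves. So the components of dimension $p-1$ of the singular set need not have connected union. This contradicts Theorem 1 of \cite{CCJS} as it is stated there.
\end{example}

The second example shows that in Theorem \ref{intro-proj}\,(1) the projective space cannot be replaced by a projective manifold on which $\det\mN$ is ample.

\begin{example}
Let $g(x_0,x_1,x_2)$ define a smooth plane curve of degree $m\geq2$. Let $M$ be the blow-up of $\Po^3$ at $[0:0:0:1]$, with exceptional divisor $E$ and hyperplane class $H$. Consider the foliation on $M$ defined by
\[
m\frac{dx_3}{x_3}-\frac{dg}{g}.
\]
This form has simple poles along $E$, along $H_0=\{x_3=0\}$, and along the strict transform $D$ of the cone $\{g=0\}$. These divisors have normal crossings, and the form has no zeros as a logarithmic form. Therefore
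\[
\det\mN=\Ol(H_0+D+E)=\Ol\big(2H+(m-1)(H-E)\big),
\]
which is ample. The singular set consists of the two disjoint curves $H_0\cap D$ and $E\cap D$. Since $q=1$, none of their points is tame.
\end{example}

\end{document}
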